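\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\rr}{\mathsf r}
\newcommand{\ww}{\mathsf w}
\newcommand{\kk}{\mathbf k}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Blow-up below the Lions exponent]{Blow-up for the forced generalized Navier--Stokes and magneto-hydrodynamic systems up to the Lions exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<\alpha<5/4$ we construct a solution of the three-dimensional incompressible Navier--Stokes equations with dissipation $(-\Delta)^\alpha$ that starts from rest, is driven by a smooth force, and becomes singular in finite time. Thus the Lions exponent $5/4$ is the exact threshold for global regularity of the forced hyperdissipative Navier--Stokes and magneto-hydrodynamic systems. The force vanishes to infinite order at the singular time, while the velocity blows up in $L^\infty$ and in the largest critical Besov space.

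\bigskip

CLASSIFICATION CODE: 35Q35, 35B44, 76D03.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity problem for the generalized magneto-hydrodynamic (MHD) system in $\R^3$,
\begin{equation}\label{MHD}
\begin{split}
&u_t+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla p=-\nu(-\Delta)^{\alpha_1}u+f,\\
&b_t+(u\cdot\nabla)b-(b\cdot\nabla)u=-\mu(-\Delta)^{\alpha_2}b,\qquad \dv u=\dv b=0 .
\end{split}
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field, $f$ a smooth force, and $\nu,\mu>0$. Its solutions with $b=0$ are those of the generalized Navier--Stokes system
\begin{equation}\label{NS}
u_t+(u\cdot\nabla)u+\nabla p=-\nu(-\Delta)^{\alpha}u+f,\qquad \dv u=0,
\end{equation}
with $\alpha=\alpha_1$. For $\alpha_1=\alpha_2=\alpha$ both systems have the scaling $u\mapsto\lambda^{2\alpha-1}u(\lambda x,\lambda^{2\alpha}t)$. The largest critical space is $\dot B^{1-2\alpha}_{\infty,\infty}$, and the energy is critical when $\alpha=5/4$.

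Smooth solutions are global for $\alpha\ge5/4$. This is due to Lions \cite{Li} for \eqref{NS} and to Wu \cite{Wu} for \eqref{MHD}; the proofs are energy estimates, which a smooth force does not affect. Tao \cite{T09} and Barbato, Morandin and Romito \cite{BMR} weakened the dissipation by a logarithm. Whether any power of $-\Delta$ between $1$ and $5/4$ is enough has remained open. The known negative results concern other forms of ill-posedness. They include norm inflation, found by Bourgain and Pavlovi\'c \cite{BP} for $\alpha=1$ and by Cheskidov and Dai \cite{CD} for \eqref{MHD} with $\alpha_1,\alpha_2\geq1$, and non-uniqueness of weak solutions for $\alpha<5/4$ \cite{LT,BCV}.

Singularities were first obtained in models \cite{T16,Pa} and, with a force of limited smoothness, for small $\alpha$ by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Recently OpenAI \cite{O} constructed a singularity for $\alpha=1$ with a smooth force; see also Lei and Ren \cite{LR}. An unforced singularity for $\alpha=1$ has been announced by Alp\"oge and Buckmaster, as reported in \cite{G}. Our aim is to cover the whole range between the classical equations and the theorem of Lions. Let $H^\infty=\bigcap_kH^k(\R^3)$.

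\begin{Theorem}\label{Mthm}
Let $1<\alpha<5/4$, $\nu>0$, and
\begin{equation}\label{range}
1-\frac1{2\alpha}<a<\frac{1+\alpha}{3\alpha}.
\end{equation}
There are $T^*>0$, a force $f\in C_c^\infty((0,\infty);H^\infty)$ that vanishes for $t\ge T^*$, and a solution $u\in C^\infty([0,T^*);H^\infty)$ of \eqref{NS} with $u(0)=0$, such that for $t$ close to $T^*$ and every $\sigma>0$,
\[
\|u(t)\|_{L^\infty}\gtrsim (T^*-t)^{-a},\qquad
\|u(t)\|_{\dot B^{-\sigma}_{\infty,\infty}}\gtrsim (T^*-t)^{-a+\frac{\sigma}{2\alpha}} .
\]
\end{Theorem}

The interval \eqref{range} is nonempty exactly when $\alpha<5/4$. Since $2\alpha a>2\alpha-1$, the critical Besov norm tends to infinity. The energy stays bounded by the energy identity. Taking $b=0$ and recalling \cite{Li,Wu}, we obtain the following.

\begin{Corollary}
If $1<\alpha_1<5/4$, then for every $\alpha_2$ system \eqref{MHD} has a solution with zero initial data and smooth force that blows up in finite time. For $\alpha_1=\alpha_2=\alpha>1$, all divergence free data in $H^\infty$ and all forces in $C_c^\infty((0,\infty);H^\infty)$ give global smooth solutions of \eqref{MHD} if and only if $\alpha\ge5/4$. The same holds for \eqref{NS}.
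\end{Corollary}

The force is essential to the construction, and it is not compactly supported in space. We make no claim about $f=0$.

The general plan comes from \cite{O}. A slender self-similar vortex solves the equations up to the divergence of a stress. If this stress lies in a certain cone, it can be supplied by short waves, which grow from negligible seeds by centrifugal instability and are then damped. The cone, the pulses of Subsection \ref{sec:pulse}, and the radial modulation in Step 6 of Subsection \ref{sec:constr} are adapted from \cite{O}. No result of that paper is used.

There are two main differences. First, the vortex of \cite{O} has velocity $\ell^{-\gamma}$ at radius $\ell$ with $\gamma$ close to $1$. We need $\gamma>2\alpha-1$, up to the value $3/2$ at which no energy may be lost between scales. We therefore build a different vortex. It has a centrifugally stable interior, in which a thin low-pressure core carries energy along the axis from a distant reservoir, and a fast oscillation distributes this energy across the radius.

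Second, $(-\Delta)^\alpha$ is nonlocal, so errors appear where there are no waves to correct them. We proceed forward in time and use the stress as a feedback control. Errors near the axis are absorbed by the hyperviscosity, which uses $\alpha>1$. Distant errors are carried by the weak outer flow.

Section \ref{sec:pre} fixes the notation and proves some linear and bilinear estimates. The vortex is built in Section \ref{sec:vortex}. Section \ref{sec:proof} contains the proof of Theorem \ref{Mthm}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
The symbols $\lesssim$ and $\sim$ denote one- and two-sided bounds up to constants. We fix a smooth even function $\chi$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The mean over a fast variable is $\langle\cdot\rangle$, and $\hat g=g/|g|$ for a vector $g$. Put
\[
\beta=\frac1{2\alpha},\qquad D=1-a,\qquad h=\beta-D,\qquad \gamma=\frac a\beta,\qquad d=2\beta-2a .
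\]
Then $2/5<\beta<1/2$, and \eqref{range} gives
\begin{equation}\label{exps}
0<h<a-\beta,\qquad 1<\gamma<\tfrac32,\qquad -D<d<0 .
\end{equation}
The map $u\mapsto cu(x,ct)$ multiplies $\nu$ by $c$, so it suffices to treat one small $\nu$. Until the last step the singular time is $t=0$.

\subsection{Axisymmetric fields}
Write $x=(y,z)\in\R^2\times\R$, $r=|y|$, $X=r^2/2$. For an axisymmetric field $v$ let $V=r\Omega e_\theta$ be its swirl part and $W$ its axial component, and set
\[
\psi=\int_0^XW\,dX,\qquad U=-\frac{\psi_z}{r}\,e_r,\qquad g=(g_\theta,g_z)=(r^2\Omega_X,\;rW_X).
\]
We call $g$ the shear. For two such fields define
\begin{equation}\label{B}
\Bb(v,v')=(U\cdot\nabla_y+W\partial_z)v'+\frac{U_r}{r}V'+P_ze_z,\qquad P=-\int_X^\infty\Omega\Omega'\,dX ,
\end{equation}
where $U_r=U\cdot e_r$. A \emph{stress} is a pair $T=(T_\theta,T_z)$ of axisymmetric functions. Let
\[
\dv_rT=\frac{\partial_r(r^2T_\theta)}{r^2}e_\theta+\frac{\partial_r(rT_z)}re_z,\qquad
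\Ii f=r\int_0^1(\varsigma^2f_\theta,\varsigma f_z)(\varsigma r)\,d\varsigma ,
\]
so that $\dv_r\Ii f=f_\theta e_\theta+f_ze_z$.

\subsection{Stages and norms}
Let $Q_0$ be small and $Q_{j+1}=Q_j^{1+\eta}$. The $j$-th \emph{stage} is the time interval $[-Q_j,-Q_{j+1}]$. On a stage we write
\[
Q=Q_j,\qquad\lambda=Q^{-\eta},\qquad\ve=Q^h,\qquad L=\log(1/Q),
\]
and express the velocity as $Q^{-a}u(y/Q^\beta,z/Q^D,t/Q)$. In these variables the time runs over $I=[-1,-1/\lambda]$, and the unforced equation is $\Ee(u)=0$, where
\[
\Ee(u)=\partial_tu+\nu\Lambda u+\ve^{-1}\PP(u\cdot\nabla_\ve u),\qquad \nabla_\ve=(\nabla_y,\ve\partial_z),\quad\Lambda=|\nabla_\ve|^{2\alpha}.
\]
The Leray projection $\PP$ and the words ``divergence free'' refer to $\nabla_\ve$. A divergence free axisymmetric field has the form $u=V+We_z+\ve U$. Since $V\cdot\nabla_yV=-\nabla_\ve P+\ve P_ze_z$, it satisfies
\begin{equation}\label{Eaxi}
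\Ee(u)=\partial_tu+\nu\Lambda u+\PP\Bb(u,u).
\end{equation}

We use the parameters
\begin{gather*}
R_0=\lambda^{C_0},\qquad R=\lambda^{C_1},\qquad \rho=\lambda^{-C_2},\qquad K=\lambda/\rho,\\
R_z=R^{2\alpha-\gamma},\qquad R_r=R^{\frac{\gamma+3}{\gamma+1}},\qquad \delta_*=R^{-\gamma-1-2\alpha}.
\end{gather*}
The constants $C_0\ll C_1\ll C_2$ are chosen in this order, and $\eta$ is chosen last. In $\lambda^C$ the exponent depends only on $\alpha$ and $a$. The letter $\Xi$ stands for a power of $\lambda$, varying from line to line, whose exponent may also depend on $C_0,C_1,C_2$, but on nothing else. It occurs finitely many times. So for small $\eta$ it is negligible against each of the fixed powers of $\ve$ below.

With $\mathcal F_z$ the Fourier transform in $z$, define
\[
|f|_s=\int\|\mathcal F_zf(\cdot,\zeta)\|_{H^s_y}\,d\zeta+Q\|f\|_{L^2_zH^s_y},\qquad \|v\|_s=|v|_s+|V|_{s+1}.
\]
We write $v=O_s(m)$, respectively $f=O(m)$, if for all $i,j\ge0$ there is $M$ such that
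\[
\|\partial_z^jv\|_{s+i}\le ML^MK^i\lambda^jm,\qquad\text{respectively}\qquad|\partial_r^i\partial_z^jf|\le ML^MK^i\lambda^jm,
\]
uniformly in $t\in I$ and in the stage. In the second case $m$ may be a function. In Section \ref{sec:vortex}, which has no stages, $O$ has its usual meaning. We fix
\[
s=2+\alpha>3,\qquad s'=(3-\alpha)/2\in(0,1),\qquad\text{so that}\quad s-s'<2\alpha .
\]

If $f$ is supported in a $z$-interval of length $\ell$, then $\int\|\mathcal F_zf\|\,d\zeta\lesssim\sup_z(\|f\|+\ell^2\|\partial_z^2f\|)$ for any norm in $y$. If $\ell\lesssim Q^{-D}$, the second term of $|f|_s$ obeys the same bound. With a dyadic decomposition in $z$, this turns the pointwise bounds below into bounds on norms and on multipliers.

The passage to the variables of the next stage is $v\mapsto v_+=\lambda^{-a}v(\lambda^{-\beta}y,\lambda^{-D}z)$. It contracts the norms:
\begin{equation}\label{contract}
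|\nabla_y^i\partial_z^jv_+|_\sigma\le\lambda^{\beta-a-\beta i-Dj}|\nabla_y^i\partial_z^jv|_\sigma,\qquad\sigma\ge0 .
\end{equation}
Meanwhile each of the parameters above changes by a factor of at most $\Xi^\eta$.

\subsection{The bilinear operator and the Stokes flow}
Let $\Ss f(t)=\int_{-1}^te^{-\nu(t-t')\Lambda}\PP f(t')\,dt'$.

\begin{Lemma}\label{le:basic}
For axisymmetric fields the following hold.
\begin{enumerate}
\item[(i)] If $v=O_s(m)$ and $v'=O_s(m')$, then $\Bb(v,v')=O_{s-1}(\lambda mm')$.
\item[(ii)] If $f=O_{s'}(m)$, then $\Ss f=O_s(m)$.
\item[(iii)] If $f=O_{s-1}(m)$ and $\tilde\chi\in C_c^\infty(\R)$ is constant near $0$, then
\[
\dv_r(\tilde\chi(r/\rho)\Ii f)=O_{s'}(\lambda^2\rho^{1-s'}m).
\]
\item[(iv)] If $v=O_s(m)$, then $\Omega=O(m)$, $g_\theta=O(m\min(r,1)^2)$ and $g_z=O(m\min(r,1))$ for $r\ge\rho/2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) We have $U=-\nabla_y\Delta_y^{-1}W_z$ and $U_r/r=-\int_0^1W_z(\varsigma y)\varsigma\,d\varsigma$. Together with the Cauchy--Schwarz inequality for $\psi_z$, this gives
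\[
\|U\|_{L^\infty_y}+\|\nabla_yU\|_{H^s_y}+\|U_r/r\|_{H^s_y}\lesssim\|W_z\|_{H^s_y}.
\]
Also $P=-\Delta_y^{-1}\dv_y\dv_y(V\otimes V')$. Now use the product estimates in $y$ and Young's inequality in $\zeta$.

(ii) Both $\PP$ and $\Lambda$ commute with taking the swirl part. The semigroup gains $s-s'$ derivatives in $y$ at the integrable cost $(t-t')^{-(s-s')/2\alpha}$.

(iii) The field equals $\tilde\chi(r/\rho)(f_\theta,f_z)+(r/\rho)\tilde\chi'(r/\rho)\,r^{-1}\Ii f$, and is supported in $r\lesssim\rho$. Apply the Sobolev inequality in $y$ for each $\zeta$. The axial part has size $m$. The swirl part has size $\rho m$, because $f_\theta$ vanishes on the axis. Each $y$-derivative costs at most $K$. So the norm is at most $(\rho K^{s'}+\rho^2K^{s'+1})m$, and likewise for the higher norms.

(iv) The fields $\nabla_y^2W$ and $\nabla_y^3V$ are bounded because $s>3$. By Taylor's formula and parity, $W_X$ and $\Omega_X$ are averages of their components along a ray.
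\end{proof}

\section{The self-similar vortex}\label{sec:vortex}

\subsection{Profiles and their stresses}
On $\{(z,t)\ne0,\ t\le0\}$ define $q>0$ by $t^2/q^2+z^2/q^{2D}=1$. This function is smooth and even in $z$, and $0\le zq_z\le q/D$. Put $Y=X/q^{2\beta}$. A function has \emph{degree} $k$ if it is multiplied by $2^k$ under $(X,z,t)\mapsto(2^{2\beta}X,2^Dz,2t)$. Limits of such functions are taken on $1\le q\le2$.

A \emph{profile} is a pair $(\Omega,W)$ of smooth functions of $X\ge0$ and $(z,t)\neq0$, $t\le0$, of degrees $-a-\beta$ and $-a$, such that
\[
\Omega_X<0\ \text{ everywhere},\qquad \Omega=X^{-(\gamma+1)/2},\quad W=0\ \text{ for }Y\ge4 .
\]
Let $\bar u=r\Omega e_\theta+We_z$, $\Gamma=2X\Omega$ and $P=-\int_X^\infty\Omega^2dX$. Then $\bar u_t+\Bb(\bar u,\bar u)+\dv_rT=0$ with $T=(A/r^2,B/r)$, where
\begin{equation}\label{AB}
\begin{split}
A&=-\partial_t\int_0^X\Gamma\,dX-\partial_z\int_0^XW\Gamma\,dX+\psi_z\Gamma,\\
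B&=-\psi_t-\partial_z\int_0^X(W^2+P)\,dX+\psi_zW .
\end{split}
\end{equation}
No derivative in $X$ occurs in these formulas. We need the moments
\begin{gather*}
M=\int_0^\infty W\,dX,\qquad F=\int_0^\infty W\Gamma\,dX,\qquad S=\int_0^\infty(X\Omega^2-W^2)\,dX,\\
H=\int_0^\infty W\big(X\Omega^2+\tfrac12W^2+P\big)\,dX .
\end{gather*}
Here $S$ is the tension of the vortex and $H$ is the energy flux along it. For $Y\ge4$ we have $B=B_\infty:=S_z-M_t$. We call the profile \emph{balanced} if $B_\infty=0$.

Set $\Pi=g\cdot T=A\Omega_X+BW_X$. The energy density $e=X\Omega^2+W^2/2$ satisfies
\[
e_t+(W\partial_z-\psi_z\partial_X)(e+P)=-\Omega A_X-WB_X .
\]
Integrating in $X$, we get
\begin{equation}\label{energy}
\int_0^\infty\Pi\,dX=\partial_t\Big(S+\frac32\int_0^\infty W^2dX\Big)+H_z .
\end{equation}

Let $\omega$ be the angle between $g/r$ and $-T/r$; both vectors are continuous up to the axis. Put
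\[
\Theta=\frac{|g|^2}{-2\Omega g_\theta}=1+\frac{W_X^2+\Omega_X\Gamma_X}{-2\Omega\Omega_X}.
\]
The inequality $\Theta>1$ is the instability criterion of \cite{LS}. At a given point, possibly on the axis, we call the profile
\begin{itemize}
\item \emph{stable} if $\Theta<1$, that is, if the matrix $\left(\begin{smallmatrix}-\Omega_X&W_X\\W_X&\Gamma_X\end{smallmatrix}\right)$ is positive definite;
\item \emph{admissible} if $\Pi/r^2<0$ and $\Theta\sin^2\omega<1$.
\end{itemize}
A stable point with $\Pi<0$ is admissible.

\begin{Proposition}\label{pr:profile}
There is a balanced profile that is admissible and has $\Theta>1$ at every point, and for which
\begin{equation}\label{Apos}
A\gtrsim q^{3\beta-a-1}\qquad\text{for }Y\ge1 .
\end{equation}
\end{Proposition}

The next lemma restores the balance after a perturbation.

\begin{Lemma}\label{le:balance}
Suppose that a family of profiles coincide on $3\le Y\le4$ and that $B_\infty,\partial_zB_\infty\to0$. Then they can be balanced by adding to $(\Omega,W)$ functions that are supported in $3\le Y\le4$ and tend to zero in $C^1$.
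\end{Lemma}
\begin{proof}
For $f$ of degree $2\beta-a-1$ put
\begin{equation}\label{prim}
m(z,t)=-\int_t^0f(0,t')\,dt'+\int_{-\infty}^t\big(f(z,t')-f(0,t')\big)\,dt' .
\end{equation}
The integrals converge since $a<2\beta<1$. The function $m$ has degree $2\beta-a$, and $m_t=f$, $m_z=\int_{-\infty}^tf_z\,dt'$. So $m$ is smooth, and it tends to zero in $C^1$ if $f,f_z\to0$.

Take $f=B_\infty$ and $0\le\phi\in C_c^\infty(3,4)$ with integral $1$. Add $mq^{-2\beta}\phi(Y)$ to $W$ and $k(z,t)q^{-a-\beta}\phi(Y)$ to $\Omega$, where $k$ is the small root of the quadratic equation which says that $S$ does not change. Its linear coefficient is positive, so $k\to0$ in $C^1$. The new $B_\infty$ is $f-m_t=0$.
\end{proof}

This correction changes the moments by $o(1)$ in $C^1$, and $A$, $B$ by $o(1)$ uniformly. For $Y\le3$ it leaves $A$ unchanged and changes $B$ by $o(1)X$.

\subsection{Construction of the profile}\label{sec:constr}
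We prove Proposition \ref{pr:profile} in six steps. The parameters of each step are fixed before the next one begins, and the letters $N$, $\delta$, $\phi$ are reused. In Steps 1--4 all functions are homogeneous under every dilation, not only the dyadic ones.

\medskip\noindent\emph{Step 1: the outer region.}
Let $\phi>0$ satisfy $\phi'<0$, and $\phi=Y^{-(\gamma+1)/2}$ for $Y\ge1$. Let $\chi_\delta$ decrease from $1$ on $[0,1]$ to $0$ on $[1+\delta,\infty)$, with $|\chi_\delta'|\le2/\delta$. Let $0\le\psi_0\in C_c^\infty(0,1)$, and take
\[
\Omega=q^{-a-\beta}\big(N(3-Y)\chi_\delta(Y)+\phi(Y)\big),\qquad\psi=zq^{2\beta-1}\psi_0(Y).
\]
For large $N$ we have $\Gamma_X\ge Nq^{-a-\beta}$ on $Y\le1$. Hence $F=-\int\psi\Gamma_X\,dX=-c_1zq^{3\beta-a-1}$ with $c_1\ge N\int\psi_0$, and
\[
-F_z\ge c_1\frac{3\beta-2a}{D}\,q^{3\beta-a-1}>0 .
\]
On the other hand $|\partial_t\int_0^X\Gamma\,dX|\lesssim Nq^{3\beta-a-1}$, uniformly in $X$, $N$ and $\delta$. Fix $\psi_0$ with a large integral. Then \eqref{Apos} holds uniformly in $\delta$. Fix $N$ so large that the profile is stable on $Y\le1$.

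For $Y\ge1$ we have $W=0$ and $B-B_\infty=\int_X^\infty P_z\,dX$. Since $P_z$ is bounded uniformly in $\delta$, this is $O(\delta)$, and it vanishes for $Y\ge1+\delta$. If $B$ is replaced by $B-B_\infty$, then $\Pi=A\Omega_X<0$ and
\[
\Theta\sin^2\omega\le\frac{r^4|\Omega_X|(B-B_\infty)^2}{2\Omega A^2}=O(\delta).
\]
We fix a small $\delta$ and obtain the following property.
\begin{quote}
$(*)$ The profile is stable on $Y\le1$. On $Y\geq1$ it satisfies \eqref{Apos}, and it is admissible once $B$ is replaced by $B-B_\infty$.
\end{quote}

\medskip\noindent\emph{Step 2: the reservoir.}
We choose a target tension and a target energy flux. Let
\[
S_0=c_2q^d+c_3|t|^d\chi(z/|t|^D),\qquad\text{where}\quad c_2q^d\ge q^d+\int_0^\infty X\Omega^2dX .
\]
The $z$-integral of the second term is a positive multiple of $|t|^{d+D}$, and $d+D>0$. So for large $c_3$ we have $\int\partial_tS_0\,dz<0$. Let $m_0$ be given by \eqref{prim} with $f=\partial_zS_0$, and put
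\[
S^*=S_0(z/N,t),\qquad m=N^{-1}m_0(z/N,t),\qquad\text{so that}\quad m_t=S^*_z .
\]
Since $N^{-1/D}q\le q(z/N,t)\le q$ and $0<1-2\beta<D$, we have
\[
S^*\ge c_2q^d,\qquad|m|\lesssim N^{-1}q^{2\beta-a},\qquad|m_z|\lesssim N^{-1}q^{2\beta-1}.
\]
Add $mq^{-2\beta}\phi(Y)$ to $W$, where $\phi\in C_c^\infty(0,1)$, $\int\phi\,dY=1$ and $\int\phi\Gamma\,dY=0$. Such $\phi$ exists because $q^{a-\beta}\Gamma$ is a nonconstant function of $Y$. Now $M=m$, and $F$ is unchanged. On $Y\ge1$ the function $A$ changes by $m_z\Gamma$, and $B-B_\infty$ does not change. So $(*)$ persists for large $N$.

Consider the function of degree $d-1$
\[
G=\partial_t\Big(S^*+\frac32\int W^2dX\Big)-\int_{Y\ge1}\Pi\,dX .
\]
Uniformly in $N$ we have $|G-S^*_t|\lesssim q^{d-1}+q^{-a}|S^*_z|$. At $t=-1$ the integral of the right side in $z$ is bounded independently of $N$, while $\int S^*_t\,dz=-cN$ with $c>0$. Fix $N$ with $\int G\,dz<0$. Choose $c_4>0$ with $\int(G+c_4q^{d-1})\,dz=0$, and define
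\[
H^*=-\int_{-\infty}^z(G+c_4q^{d-1})\,dz=\int_z^\infty(G+c_4q^{d-1})\,dz .
\]
The two formulas show that $H^*$ is smooth up to $t=0$ for $z\ne0$. It has the degree of $H$, and $G+H^*_z<0$.

\medskip\noindent\emph{Step 3: the core.}
Put $k=q^{-d}(S^*-S)\ge1$ and $X_c=q^{2\beta}e^{-k/\delta^2}$. Take $\phi\in C_c^\infty(1,2)$ with $\int\phi(x)(1+x)^{-2}dx=1$. Add to the profile
\[
\Omega_c=\frac{\delta q^{\beta-a}\chi(4Y)}{X+X_c},\qquad W_c=\delta^{-2}q^{-d}(H-H^*)\,\phi(X/X_c),
\]
and let $\delta\to0$. This does not decrease $-\Omega_X$, and it decreases $\Gamma_X$ by at most $O(\delta)$. On the support of $W_c$,
\[
W_X^2\lesssim\delta^{-4}X_c^{-2}\ll\delta^2X_c^{-3}\lesssim-\Omega_X\Gamma_X .
\]
So the profile stays stable on $Y\le1$.

We have $\int X\Omega_c^2\,dX=kq^d+O(\delta^2)$. On the support of $W_c$,
\[
X\Omega^2+P=-\delta^2q^d\frac{X_c}{(X+X_c)^2}+O(\delta^{-1}).
\]
All other new contributions to the moments and to $\int_{Y\le1}\Gamma\,dX$ are $O(\delta)$. A derivative in $(z,t)$ that falls on $X_c$ costs a power of $1/\delta$, but in each error term it also brings a factor $X_c$. Therefore, with all derivatives,
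\[
S\to S^*,\qquad H\to H^*,\qquad M\to m,\qquad B_\infty\to0,
\]
while $F$, $\int W^2dX$ and $\int_{Y\le1}\Gamma\,dX$ tend to their old values. Apply Lemma \ref{le:balance}. By \eqref{energy}, $\int_{Y\le1}\Pi\,dX\to G+H^*_z$. For small $\delta$ we obtain a balanced profile with $(*)$ and
\begin{equation}\label{budget}
\int_{Y\le1}\Pi\,dX<0 .
\end{equation}

\medskip\noindent\emph{Step 4: the axis.}
On the axis $-B_X=W_t+\partial_z(W^2/2+P)$, and so far $W=0$ there. Let $V_0=N\int_{-\infty}^tq^{-a-1}dt'$, with $N$ so large that $\partial_tV_0+P_z>0$ on the axis. With $\ell=\delta q^\beta$, add a thin tube with the profile of Gold and Hoyle \cite{GH}:
\[
\Omega_0=\frac{V_0\ell\,\chi(4Y)}{2X+\ell^2},\qquad W_0=\ell\,\Omega_0 .
\]
For $Y\le1/4$ its stability matrix is
\[
\frac{2V_0\ell}{(2X+\ell^2)^{2}}\begin{pmatrix}1&-\ell\\-\ell&\ell^2\end{pmatrix}\ge0,
\]
and elsewhere it is $O(\delta)$. So stability persists. The moments, $\int W^2dX$ and $\int_{Y\le1}\Gamma\,dX$ change by $o(1)$ with all derivatives. On the axis $W$ becomes $V_0$, and $P$ changes by $-V_0^2/2+o(1)$, again with all derivatives. After Lemma \ref{le:balance} we have $(*)$, \eqref{budget}, and $B_X<0$ on the axis.

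Next, keep $W$ for $Y\ge2Y_0$ and replace $W_X$ by
\[
\Big(\tfrac12\chi(Y/Y_0)+\chi(2Y/Y_0)\Big)\sqrt{-\Omega_X\Gamma_X}+\big(1-\chi(Y/Y_0)\big)W_X .
\]
Then $\Theta>1$ on the axis, and the profile is stable on $Y_0\le Y\le1$ by convexity. As $Y_0\to0$, the function $W$ and its derivatives in $(z,t)$ change by $O(Y_0)$. By \eqref{AB}, so does $B/X$, and $A=O(X^2)$ uniformly. On $Y\le Y_0$ we thus have $W_X\sim1$, $-B/X\sim1$, $\Theta\lesssim1$ and $\omega=O(r)$. Fix a small $Y_0$ and apply Lemma \ref{le:balance}. The profile is now admissible for $Y\le Y_0$ and for $Y\ge1$. On $J=\{Y_0\le Y\le1\}$ it is stable, and $\int_J\Pi\,dX<0$.

\medskip\noindent\emph{Step 5: radial transport of energy.}
Since $\Pi<0$ at both ends of $J$ and $\int_J\Pi\,dX<0$, there is a smooth $\mathsf h$ of degree $d-1$, supported in the interior of $J$, with $\Pi+\mathsf h_X<0$ on $J$. Introduce the fast variable $\sigma=t/\delta^2$, and denote $\partial_\sigma$ by a dot. Add $\delta\psi_1$ to $\psi$ and $\partial_X(\delta G_1+\delta^2G_2)$ to $\Gamma$. Here $\psi_1,G_1,G_2$ are supported in the interior of $J$ and are locally trigonometric polynomials in $\sigma$. By \eqref{AB}, the new value of $\Pi$ is
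\[
\Pi-\frac{\dot G_1\Omega_X+\dot\psi_1W_X}{\delta}-\dot G_2\Omega_X-\Big[\dot G_1\,\partial_X\frac{\partial_XG_1}{2X}+\dot\psi_1\partial_X^2\psi_1\Big]+O(\delta).
\]
Take $G_1=\mathsf b\psi_1$ with $\mathsf b=-W_X/\Omega_X$. This removes the large term. The bracket has mean
\[
\partial_X\Big(\big(1+\tfrac{\mathsf b^2}{2X}\big)\langle\dot\psi_1\partial_X\psi_1\rangle\Big),
\]
and we choose $G_2$, of mean zero, to cancel its oscillating part.

Let $\varphi\in C_c^\infty(0,\infty)$ satisfy $\sum_{n\in\mathbb Z}2^{-n}q\,\varphi(2^{-n}q)^2=1$, and take
\[
\psi_1=\sum_n\varphi(2^{-n}q)\big(f_+\cos(2^{-n}\sigma+Y)+f_-\cos(3\cdot2^{-n}\sigma-Y)\big),
\]
with $f_\pm$ of degree $2\beta-a$. All frequencies are distinct, so
\[
\langle\dot\psi_1\partial_X\psi_1\rangle=\tfrac12q^{-1-2\beta}(f_+^2-3f_-^2).
\]
Every smooth $f$ is a difference of squares: $4f=(f+\tilde\chi)^2-(f-\tilde\chi)^2$ for a cutoff $\tilde\chi$ equal to $1$ on its support. So we can choose $f_\pm$ for which the mean of the bracket is $-\mathsf h_X$. The new $\Pi$ is then $\Pi+\mathsf h_X+O(\delta)<0$ on $J$, and $J$ remains stable.

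The moment $M$ is unchanged, and $S$, $F$ change by $O(\delta)$ with all $z$-derivatives. Outside $J$, the functions $A$ and $B$ change by $O(\delta)\min(Y,1)^2$ and $O(\delta)\min(Y,1)$. After Lemma \ref{le:balance} the profile is admissible everywhere.

\medskip\noindent\emph{Step 6: instability.}
We have $\inf\Theta>1$ on $Y\le Y_1$ for some $Y_1>0$. The same is true on $Y\ge2$, where $\Theta$ is close to $(\gamma+1)/2$. On $Y_1\le Y\le2$ write $g=\mathsf a(-1,\mathsf t)$ with $\mathsf a>0$. Then $\Theta=\mathsf a(1+\mathsf t^2)/2\Omega$, and $\hat T_\theta-\mathsf t\hat T_z\ge2c$ for some $c>0$. For $\phi\in\R/2\pi\mathbb Z$ let
\[
\mathsf f=\frac{c}{\hat T_z}\Big(1-\frac{e^{N\hat T_z\sin\phi}}{\langle e^{N\hat T_z\sin\phi}\rangle}\Big).
\]
This function is smooth across $\hat T_z=0$, has mean zero, and satisfies $\hat T_z\mathsf f\le c$. The variance of $e^{x\sin\phi}/\langle e^{x\sin\phi}\rangle$ is comparable to $\min(x^2,|x|^{1/2})$. Hence we can fix $N$ with $\mathsf v:=\mathsf a\langle\mathsf f^2\rangle/2\Omega\ge2$. For $0\le k\le1$ consider the loop
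\[
g'(\phi)=\mathsf a'(-1,\mathsf t'),\qquad \mathsf t'=\mathsf t+k\mathsf f,\qquad\mathsf a'=\mathsf a\,\frac{\langle1+\mathsf t'^2\rangle}{1+\mathsf t'^2}.
\]
In the parameter $\varsigma$ given by $d\varsigma=(\mathsf a/\mathsf a')\,d\phi/2\pi$, it has period $1$ and mean $g$. Along it $\Theta$ takes the constant value $\Theta'=\Theta+k^2\mathsf v$. Moreover $\hat T_\theta-\mathsf t'\hat T_z\ge c$. So the angle $\omega'$ between $g'$ and $-T$ is acute, with $\sin^2\omega'\le1-2\delta$ for a small $\delta$ independent of $k$.

Take $k=\tilde\chi(\Theta)\sqrt{(1+2\delta-\Theta)/\mathsf v}$, where the cutoff $\tilde\chi$ equals $1$ on $(-\infty,1]$ and $0$ on $[1+\delta,\infty)$. Then $\Theta'>1$ everywhere, and $\Theta'\le1+2\delta$ where $k\ne0$. Thus $\Theta'\sin^2\omega'<1$ along all the loops. For small $\delta$ they are constant near $Y=Y_1$ and $Y=2$.

Let $\mathcal A(X,z,t,\varsigma)$ be the primitive in $\varsigma$, of mean zero, of $((g'_\theta-g_\theta)/r^2,(g'_z-g_z)/r)$. Add
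\[
n^{-1}X\mathcal A(X,z,t,n\log X),\qquad 2\beta n\log2\in\mathbb N,
\]
to $(\Omega,W)$. The degrees are preserved, and the new shear is $g'+O(1/n)$. The profile and all its derivatives in $(z,t)$ change by $O(1/n)$. By \eqref{AB}, so do $T/r$, $A$, $B_\infty$ and $\partial_zB_\infty$. A large $n$ and Lemma \ref{le:balance} complete the proof of Proposition \ref{pr:profile}. \qed

\subsection{Adding the dissipation}
Fix this profile, and put $\bar T=T-\nu\Ii|\nabla_y|^{2\alpha}\bar u$. Both terms have the same degree because $2\alpha\beta=1$, and
\begin{equation}\label{base}
\bar u_t+\nu|\nabla_y|^{2\alpha}\bar u+\Bb(\bar u,\bar u)+\dv_r\bar T=0 .
\end{equation}
Let $q\sim1$ and $r\ge1$. The swirl part of $|\nabla_y|^{2\alpha}\bar u$ is $O(r^{-\gamma-2\alpha})$, and $\gamma+2\alpha>3$. The axial part is $O(r^{-2-2\alpha})$ and has integral zero. Each $y$-derivative gains a factor $1/r$. Hence $|\bar T-T|\lesssim\nu r(1+r)^{-3}\sim\nu|T|$ for all $r$. We fix $\nu$ so small that, with $\omega$ now computed from $\bar T$,
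\begin{equation}\label{cone}
1<\inf\Theta\le\sup\Theta<\infty,\qquad\omega<\pi/2,\qquad\sup\Theta\sin^2\omega<1 .
\end{equation}
With $\rr=r+q^\beta$, and $\bar U$ the field $U$ of $\bar u$, scaling gives
\begin{equation}\label{sym}
\begin{gathered}
|\nabla_y^i\partial_z^j\bar u|\lesssim\rr^{-\gamma-i}q^{-Dj},\qquad
|\nabla_y^i\partial_z^j\bar U|\lesssim q^{2\beta-1-Dj}\rr^{-1-i},\\
|\nabla_y^i\partial_z^j\dv_r\bar T|\lesssim q^{3\beta-a-1-Dj}\rr^{-3-i},
\end{gathered}
\end{equation}
\begin{equation}\label{size}
\Omega\sim\rr^{-\gamma-1},\quad-g_\theta\sim r^2\rr^{-\gamma-3},\quad|g|\sim r\rr^{-\gamma-2},\quad|\bar T|\sim q^{3\beta-a-1}r\rr^{-3}.
\end{equation}
The upper bounds for $\Omega$, $g_\theta$, $g$, $\bar T$ persist under $r\partial_r$, $q^D\partial_z$ and $q\partial_t$. Relations \eqref{base}--\eqref{size} hold uniformly in the variables of every stage. There $q\ge1/\lambda$.

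\section{Proof of the main result}\label{sec:proof}

We first localize $\bar u$ to a reference flow $u^*$. On each stage we then construct a flow that stays close to $u^*$ on average and solves the unforced equation to any prescribed order.

\subsection{The reference flow}
On each stage let
\[
\chi_z=\chi(z/R_z),\qquad\chi_r=\chi(r/R_r),\qquad\chi_w=\chi_z\chi_r(1-\chi(r/\rho)).
\]
The waves will supply the stress $\chi_w^2\bar T$. The distant part of $\bar T$ is not supplied, and its absence changes the flow. In the original variables define
\[
v^z=\int_{-Q_0}^t(1-\chi_z^2)\dv_r\bar T\,dt',\qquad v^r=\int_{-Q_0}^t\chi_z^2\dv_r\big((1-\chi_r^2)\bar T\big)\,dt',
\]
using at time $t'$ the cutoffs of the stage that contains $t'$. In the variables of a stage put
\[
u^0=\chi(Q^Dz)\bar u,\qquad u^*=\PP\big[\chi(Q^Dz)(\bar u+v^z+v^r)\big].
\]
In the original variables $u^*$ is a single field, continuous in time across the stages.

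\begin{Lemma}\label{le:ref}
We have $u^0=O_s(\lambda^C)$, $u^*-u^0=O_s(\lambda^{-2})$, and
\begin{gather}
u^*-\chi(Q^Dz)(\bar u+v^z+v^r)=O_s(\Xi\ve^{1/2}),\label{proj}\\
\Ee(u^*)+\PP\dv_r(\chi_w^2\bar T)=O_{s'}(\delta_*).\label{refres}
\end{gather}
\end{Lemma}
\begin{proof}
The first bound follows from \eqref{sym}, since $\gamma>1$. The field $v^z$ is supported in $|z|\ge R_z$, where $q^\beta\ge R$. The field $v^r$ is supported in $r\ge R_r$. Up to powers of $L$,
\begin{equation}\label{dump}
|\nabla_y^i\partial_z^jv^z|_0\lesssim R^{1-\gamma-2\alpha-i}R_z^{-j},\qquad|\nabla_y^i\partial_z^jv^r|_0\lesssim\lambda^{C+j}R_r^{-2-i}.
\end{equation}
For the contribution of the current stage this follows from \eqref{sym} and \eqref{size}. By \eqref{contract}, the earlier stages contribute a geometrically smaller sum. Their contributions vanish where $r\le3R_r$ and $|z|\le3R_z$.

The operator $1-\PP$ annihilates swirl. On $We_z$ its symbol is at most $(\ve|\zeta|/|\xi|)^{1/2}$, where $\xi$ is dual to $y$. Also $|\nabla_y|^{-1/2}$ maps $L^{4/3}_y$ to $L^2_y$. A dyadic piece of $u^0$ with $q\geq1$ therefore contributes $\ve^{1/2}q^{\beta-a+h/2}$, which is summable by \eqref{exps}. The pieces with $q\le1$ and the current parts of $v^z,v^r$ contribute $\Xi\ve^{1/2}$. The earlier parts are again summed by \eqref{contract}, as $a-\beta>h$. This proves \eqref{proj}, and with \eqref{dump} the second bound.

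Let $\tilde v=v^z+v^r$. The field $\bar u+\tilde v$ satisfies \eqref{base} with the stress $\chi_z^2\chi_r^2\bar T$ and the error
\[
\nu|\nabla_y|^{2\alpha}\tilde v+\Bb(\bar u,\tilde v)+\Bb(\tilde v,\bar u)+\Bb(\tilde v,\tilde v).
\]
In $\Bb(\tilde v,\bar u)$ we write $U\cdot\nabla_y=(U_r/r)\,y\cdot\nabla_y$. On $|z|\ge R_z$,
\[
|\bar u|+r|\nabla_y\bar u|\lesssim R^{-\gamma},\qquad|\bar U|\lesssim R^{1-2\alpha},\qquad|\bar U|/r\lesssim R^{-2\alpha},
\]
and each $\partial_z$ gives a factor $R_z^{-1}=R^{\gamma-2\alpha}$. So every term linear in $v^z$ gains $R^{-2\alpha}$ over \eqref{dump}. On $r\ge R_r$ we have $|\bar u|+r|\nabla_y\bar u|\lesssim R_r^{-\gamma}$ and $|\bar U|\lesssim\lambda/r$, and the field $U$ of $v^r$ is supported there. So every term linear in $v^r$ gains $\lambda^CR_r^{-\gamma}$. With Lemma \ref{le:basic}(i) for the last term, the error is $O_{s'}$ of
\[
R^{1-\gamma-4\alpha}+\lambda^CR_r^{-2-\gamma}+\lambda^CR^{2-2\gamma-4\alpha}\le\delta_* .
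\]
Here we used $\alpha>1$, $\gamma+2\alpha>3$, $R_r^{-2-\gamma}\le R^{-\gamma-4}$, and took $C_1$ large.

Three more errors are $O_{s'}(\Xi\ve^{1/2})$. One comes from \eqref{proj}. One comes from $\Lambda-|\nabla_y|^{2\alpha}$, whose symbol is $\lesssim\ve^2\zeta^2(|\xi|+|\zeta|)^{2\alpha-2}$. One comes from the cutoff $\chi(Q^Dz)$, which varies only where $\bar u+\tilde v=O_s(Q^{a-\beta})$. Finally, by Lemma \ref{le:basic}(iii), replacing $\chi_z^2\chi_r^2$ with $\chi_w^2$ costs $O_{s'}(\lambda^C\rho^{1-s'})$. This is $O_{s'}(\delta_*)$ for large $C_2$.
\end{proof}

The next three subsections prove the following statement.

\begin{Proposition}\label{pr:stage}
For every $n$ there is $Q(n)>0$ such that the following holds on each stage with $Q\le Q(n)$. Let $v_0$ be axisymmetric and divergence free, with $\|v_0\|_s\le\delta_*$ and Fourier support in $\{|\xi|\le K,\ |\zeta|\le\lambda\}$. Then there is a divergence free $u\in C^1(I;H^\infty)$ with $u(-1)=u^*(-1)+v_0$ and
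\[
\|\Ee(u)\|_{H^n}\le Q^n,\qquad\|u\|_{H^k}\le Q^{-C(k+1)}\quad(k\le n),
\]
where $C$ does not depend on $n$. The average of $u$ over rotations about the axis is $u^*+O_s(\delta_*)$, and $u$ is axisymmetric at the final time.
\end{Proposition}

From now on the constants in $O$ and $O_s$ may depend on $n$, but not on $v_0$.

\subsection{Analysis of the mean flow}
For an axisymmetric $v$ define the feedback stress $\Sigma[v]=-\chi_1\Ii(\chi_0f_v)$, where
\begin{gather*}
f_v=\Bb(u^0,v)+\Bb(v,u^0),\\
\chi_0=\chi(r/R_0)\chi(z/R_0),\qquad\chi_1=\chi(r/R_0^2)\big(1-\chi(r/2\rho)\big).
\end{gather*}
It is linear in $v$, and $\chi_w=1$ on its support. Put
\[
\Ll_uv=\Bb(u,v)+\Bb(v,u)+\dv_r\Sigma[v].
\]

\begin{Lemma}\label{le:feedback}
Let $u=u^0+O_s(\lambda^{-2})$, and let $v=O_s(m)$ be divergence free. Then $\Sigma[v]=O(\lambda^Crm)$ and $\Ll_uv=O_{s'}(m/\lambda)$.
\end{Lemma}
\begin{proof}
By Lemma \ref{le:basic}(i) we may assume $u=u^0$, and $f_v=O_{s-1}(\lambda^Cm)$. This gives the first claim. The radial part of $v$ is $\ve U$, so the radial part of $f_v$ is $O_{s-1}(\ve\lambda^Cm)$. Up to that part,
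\[
\Ll_uv=(1-\chi_0)f_v+\dv_r\big((1-\chi_1)\Ii(\chi_0f_v)\big).
\]
The first term involves $u^0$ and its field $U$ only where $r\ge R_0$ or $|z|\ge R_0$; for the pressure, recall that \eqref{B} integrates outward. By \eqref{sym} and $\gamma>1$, this term is $O_{s-1}(\lambda^CR_0^{-c}m)$ for some $c>0$.

The second term has a part in $r\le4\rho$, which is $O_{s'}(\lambda^C\rho^{1-s'}m)$ by Lemma \ref{le:basic}(iii). The rest equals $-R_0^{-2}\chi'(r/R_0^2)\Ii(\chi_0f_v)$. There the components of $\Ii(\chi_0f_v)$ are multiples of $r^{-2}$ and $r^{-1}$, of size at most $CR_0\|\chi_0f_v\|_{L^2_y}/r$. So this part is $O_{s'}(\lambda^CR_0^{-1}m)$. Take $C_0$ large.
\end{proof}

Let $f^*$ be the left side of \eqref{refres}. Starting from $0$, iterate the map
\[
v\mapsto e^{-\nu(t+1)\Lambda}v_0-\Ss\big(f^*+\Ll_{u^*}v+\Bb(v,v)\big).
\]
By Lemmas \ref{le:basic} and \ref{le:feedback}, the iterates are $O_s(\delta_*)$, and each successive difference gains a factor $1/\lambda$. We stop after finitely many steps at $v_1$, and put $u_1=u^*+v_1$ and $T_1=\bar T+\Sigma[v_1]$. By \eqref{Eaxi},
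\begin{equation}\label{mean}
\Ee(u_1)+\PP\dv_r(\chi_w^2T_1)\approx0,\qquad u_1(-1)=u^*(-1)+v_0 .
\end{equation}
Here and below $\approx$ denotes equality up to an error of at most $Q^{n+2}$ in $H^n$.

Let $\mathcal Z=\{\rho/2\le r\le3R_r,\ |z|\le3R_z\}$. On $\mathcal Z$, compare the quantities $\Omega,g_\theta,g$ of $u_1$ with those of $\bar u$, and compare $T_1$ with $\bar T$. Relative to the sizes \eqref{size}, the differences are as follows.
\begin{itemize}
\item The field $v_1$ and the error \eqref{proj} contribute $O(\delta_*R^{\gamma+3})=O(R^{2-2\alpha})$, by Lemma \ref{le:basic}(iv) and the choice of $R_r$.
\item The fields $v^z$ and $v^r$ contribute $O(R^{-2\alpha}+\lambda^CR_r^{\gamma-3})$, by \eqref{sym} and \eqref{size}. Only the current stage matters here.
\item The stress $\Sigma[v_1]$ contributes $O(R_0^C\delta_*)$.
\end{itemize}
All of these are $O(1/\lambda)$ for large $C_1$. Hence $(u_1,T_1)$ satisfies \eqref{cone} and \eqref{size} on $\mathcal Z$. Its time derivative is $O(\Xi)$.

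A \emph{cell} is a set $\{|r-r_0|<1/K,\ |z-z_0|<1/\lambda\}\subset\mathcal Z$. Note that $1/(rK)\le2/\lambda$ and $q^{-D}/\lambda\le\lambda^{-1/2}$. So on a cell, at a fixed time,
\begin{equation}\label{slow}
f=f(r_0,z_0)+O\big(\lambda^{-1/2}|f(r_0,z_0)|\big)\qquad\text{for }f=r,\ \Omega,\ g_\theta,\ g,\ T_1 .
\end{equation}
The sizes of these quantities lie between $1/\Xi$ and $\Xi$.

\subsection{Growth and decay of a pulse}\label{sec:pulse}
Cover the support of $\chi_w$ by at most $\Xi$ cells, with cutoffs $\chi_{\rm cell}=O(1)$ whose squares sum to $1$ there. Divide $I$ into equal \emph{periods} of length comparable to $\ve\Xi$. In each period every cell receives two \emph{pulses}, labelled $\pm$. All pulses occupy pairwise disjoint time windows, whose lengths are given below. Put
\[
\kappa=\ve^{-\beta},\qquad\ee^3=\ve^{1/2-\beta}.
\]
Then $\ve\kappa^{2\alpha}=1$, and each of $\kappa^{-1}$, $\ve\kappa$, $\ve^{1/2}\kappa$ is at most $\ee^3$.

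\medskip\noindent\emph{Wave vectors.}
In this paragraph $\Omega$ and $g$ are those of $u_1$ at the beginning of the period. By \eqref{cone} there is a constant $p_0$ such that, with a uniform margin,
\begin{equation}\label{p0}
\tan\omega<\frac{p_0}{\sqrt{1+p_0^2}}\,(\Theta-1)^{-1/2}.
\end{equation}
For constants $k_1,k_2$ let $\kk=(k_1/r,k_2)$, a vector in the $(e_\theta,e_z)$ plane. Let $\mathbf e$ be a unit vector in that plane orthogonal to $\kk$, and put
\begin{gather*}
c=-2\Omega\,\mathbf e_\theta,\qquad b=g\cdot\mathbf e-c,\\
\mathsf G(p)=\sqrt{\frac{bc}{1+p^2}},\qquad\mathsf D(p)=\nu|\kk|^{2\alpha}(1+p^2)^\alpha .
\end{gather*}
Choose $k_1,k_2$ so that at the center of the cell
\[
\hat\kk=\hat g^\perp\cos\vartheta\mp\hat g\sin\vartheta,\qquad\vartheta=L^{-6}|\hat g_\theta|,\qquad\mathsf G(p_0)=\mathsf D(p_0),
\]
and take $\mathbf e$ close to $\hat g$. Then move $k_1$ by at most $1/\kappa$ so that $\kappa k_1$ is a nonzero integer.

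We have $|\hat\kk_z|=|\mathbf e_\theta|\sim|\hat g_\theta|$, and so \eqref{slow} shows that $\hat\kk\cdot g$ varies by $O(\lambda^{-1/2}|g_\theta|)$ on the cell. Hence, throughout the cell,
\[
b\sim c\sim|g|,\qquad b/c=\Theta-1+o(1),\qquad-\hat\kk\cdot g=\pm\vartheta|g|(1+o(1)).
\]
Define $p_*(r,z)=\pm p_0+O(\lambda^{-1/2})$ by $\mathsf G(p_*)=\mathsf D(p_*)$.

Let $\sigma=(t-t_0)/\ve$, where $t_0$ is the center of the window. The window is $|\sigma|\le2\sigma_*$, where $\sigma_*=L/(|g|\sqrt\vartheta)\le\Xi$ is evaluated at the center of the cell. Put
\[
\bar p=p_*-\sigma\,\hat\kk\cdot g,\qquad E=\exp\int_0^\sigma(\mathsf G-\mathsf D)(\bar p)\,d\sigma .
\]
On the window $|\bar p-p_*|\lesssim L^{-2}$, and $|\bar p|$ increases. Therefore $(\mathsf G-\mathsf D)(\bar p)$ equals $-\sigma\vartheta|g|^2$ times a function that is $O(1)$ and comparable to $1$. It follows that
\begin{equation}\label{env}
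-\log E\sim L^2\sigma^2/\sigma_*^2,\qquad\log E=O(1).
\end{equation}
In particular, $E$ is smaller than every power of $Q$ for $|\sigma|\ge\sigma_*$.

\medskip\noindent\emph{Amplitudes.}
Now let $\Omega,W,g$ be those of the time dependent flow $u_1+v$, where $v=O_s(\ee)$ is axisymmetric and divergence free. On the period they differ from the frozen values by $O(\Xi\ee)$. We keep $\kk,\mathbf e,b,c,p_*,E$ as above. Define
\begin{gather*}
\Phi=k_1\theta+\frac{k_2z}\ve+\int_{r_0}^rp_*|\kk|\,dr-\int_0^\sigma(k_1\Omega+k_2W)\,d\sigma,\\
p=\Phi_r/|\kk|,\qquad N=|\kk|(pe_r+\hat\kk).
\end{gather*}
Then $p_\sigma=-\hat\kk\cdot g$ and $p=\bar p+O(\Xi\ee)$. Since the radial velocity is $O(\ve\Xi)$,
\begin{equation}\label{eik}
\nabla_\ve\Phi=N+O(\ve\Xi),\qquad\big(\partial_\sigma+(u_1+v)\cdot\nabla_\ve\big)\Phi=O(\ve\Xi).
\end{equation}

A \emph{wave profile} is a function of $(r,z,\sigma,\phi)$ that is $2\pi$-periodic in $\phi$ with mean zero. Vectors are given by their cylindrical components, and derivatives in $\phi$ cost nothing in the notation $O$. For wave profiles $\ww\perp N$ and $\varpi$ let
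\[
\Ll_0(\ww,\varpi)=\ww_\sigma-2\Omega\ww_\theta e_r+(2\Omega e_\theta+g)\ww_r+\nu|N|^{2\alpha}|\partial_\phi|^{2\alpha}\ww+\varpi N ,
\]
where $\ww_r,\ww_\theta$ are components and $\ww_\sigma=\partial_\sigma\ww$. We call an estimate \emph{Lipschitz} if changing $v$ by $O_s(m)$ changes the estimated quantity by $O(\Xi m)$ times its bound.

\begin{Lemma}\label{le:pulse}
(i) For a wave profile $f=O(mE)$, the solution of $\Ll_0(\ww,\varpi)=f$ with $\ww=0$ at $\sigma=-2\sigma_*$ satisfies $\ww,\ww_\sigma,\varpi=O(\Xi mE)$.

(ii) There are solutions of $\Ll_0(\ww^\pm,\varpi^\pm)=0$ with $\ww^\pm,\ww^\pm_\sigma,\varpi^\pm=O(\Xi E)$ such that, at each point of the cell,
\[
\sum_\pm\chi(\sigma/\sigma_*)^2\big\langle\ww^\pm_r(\ww^\pm_\theta,\ww^\pm_z)\big\rangle\qquad\text{and}\qquad T_1+\Sigma[v]
\]
have the same average over the period.

All these estimates are Lipschitz.
\end{Lemma}
\begin{proof}
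Write $\ww=\ww_1(e_r-p\hat\kk)+\ww_2\mathbf e$. Take the scalar products of the equation with $e_r-p\hat\kk$ and with $\mathbf e$. The terms with $\Omega\hat\kk_\theta$ cancel. Leaving aside the damping and the source, we get
\[
\partial_\sigma\big((1+p^2)\ww_1\big)=2\Omega\mathbf e_\theta\,\ww_2,\qquad\partial_\sigma\ww_2=-(g\cdot\mathbf e+2\Omega\mathbf e_\theta)\,\ww_1 .
\]
The coefficients on the right are $-c$ and $-b$, up to $O(\Xi\ee)$. Put
\[
Z_{1,2}=E^{-1}\Big(\sqrt{b(1+p^2)/c}\;\ww_1\mp\ww_2\Big).
\]
The $l$-th Fourier coefficient in $\phi$ then satisfies
\[
Z_\sigma=-\operatorname{diag}(0,2\mathsf G)Z-(|l|^{2\alpha}-1)\mathsf DZ+\mathsf MZ+\tilde f .
\]
Here $\tilde f=O(m)$ decays faster than any power of $l$. The entries of $\mathsf M$ are $-pp_\sigma/(2+2p^2)+O(\Xi\ee)$. So $\sigma_*\mathsf M=O(1)$ and $|\sigma_*\mathsf M|\lesssim L^{-2}$.

The diagonal damping rates are nonnegative, and each is $O$ of itself. Their forward propagator is therefore at most $1$ and is $O(1)$, uniformly in $l$. Duhamel's formula and induction on the number of derivatives give $Z=O(\sigma_*m)$. The equation bounds $\ww_\sigma$, and its component along $N$ determines $\varpi$. This proves (i).

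For (ii), take $f=0$ and $Z=(1,0)\cos\phi$ at $\sigma=-2\sigma_*$. Then $Z=O(1)$, and $Z$ stays within $CL^{-2}$ of its initial value. We have $\ww_r(\ww_\theta,\ww_z)=\ww_1(\ww_2\mathbf e-p\ww_1\hat\kk)$. So the two pulses have the averaged stresses
\[
T^\pm=\mathsf h_\pm\Big(-\hat g\mp\frac{p_0}{\sqrt{1+p_0^2}}(\Theta-1)^{-1/2}\hat g^\perp+o(1)\Big).
\]
By \eqref{env}, the positive factors $\mathsf h_\pm$ are comparable to a constant between $1/\Xi$ and $1$, and $T^\pm=O(\mathsf h_\pm)$. The average of $T_1+\Sigma[v]$ over the period differs from the frozen $T_1$ by $O(\Xi\ee)$. By \eqref{p0} it equals $c_+T^++c_-T^-$ with $c_\pm\sim|T_1|/\mathsf h_\pm$ and $c_\pm=O(|T_1|/\mathsf h_\pm)$. Multiply the two solutions by $\sqrt{c_\pm}$.

Changing $v$ by $O_s(m)$ changes $p$, $\mathsf G$, $\mathsf D$ and $\mathsf M$ by $O(\Xi m)$. The Lipschitz bounds follow by applying the same Duhamel estimate to the difference of two solutions.
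\end{proof}

\subsection{Interaction of the pulses with the mean flow}
To each pulse we attach an unknown wave profile $f=O(\ee^2E)$, supported where $\chi_{\rm cell}$ is. Let $(\ww',\varpi')$ be the corresponding solution from Lemma \ref{le:pulse}(i), and put
\begin{gather*}
(\ww,\varpi)=\chi(\sigma/\sigma_*)\big[\chi_w\chi_{\rm cell}(\ww^\pm,\varpi^\pm)+(\ww',\varpi')\big],\\
w=-\kappa^{-1}\nabla_\ve\times\Big(|N|^{-2}N\times\partial_\phi^{-1}\ww\,\Big|_{\phi=\kappa\Phi}\Big).
\end{gather*}
The field $w$ is divergence free. Its wave profile is $\ww+O(\Xi\kappa^{-1}E)$, and the same error bound holds for the $\sigma$-derivative. Since $\kappa k_1$ is a nonzero integer, $w$ is single valued, and averaging over rotations is averaging in $\phi$. We take
\[
u=u_1+v+\ve^{1/2}\sum w ,
\]
the sum being over all pulses. At most one term of the sum is nonzero at any time. Hence
\begin{equation}\label{split}
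\Ee(u)=\Ee(u_1+v)+\PP\dv_\ve\sum\langle w\otimes w\rangle+\ve^{-1/2}\PP\sum\mathcal W,
\end{equation}
where, after adding a gradient,
\begin{align*}
\mathcal W={}&w_\sigma+(u_1+v)\cdot\nabla_\ve w+w\cdot\nabla_\ve(u_1+v)+\ve\nu\Lambda w\\
&+\ve^{1/2}\dv_\ve\big(w\otimes w-\langle w\otimes w\rangle\big)+\kappa^{-1}\nabla_\ve\partial_\phi^{-1}\varpi .
\end{align*}

\medskip\noindent\emph{The oscillating part.}
We use the standard expansion of a Fourier multiplier on an oscillating function \cite[Ch.~VIII]{Ta}. If $\mathsf a\in C_c^\infty$ and the real phase $\Psi$ has no critical point on the support of $\mathsf a$, then for $|\varkappa|\ge1$,
\[
\Big\|(-\Delta)^\alpha(\mathsf ae^{i\varkappa\Psi})-|\varkappa|^{2\alpha}e^{i\varkappa\Psi}\sum_{j<J}\varkappa^{-j}\mathcal D_j\mathsf a\Big\|_{H^k}\lesssim|\varkappa|^{2\alpha+k-J}.
\]
Here $\mathcal D_0=|\nabla\Psi|^{2\alpha}$. The $\mathcal D_j$ are differential operators whose coefficients are polynomials in the derivatives of $\Psi$ and in powers of $|\nabla\Psi|$. The constant depends polynomially on $1/|\nabla\Psi|$ and on finitely many derivatives of $\mathsf a$ and $\Psi$. The singularity of the symbol at the origin is harmless, by non-stationary phase.

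Apply this to each harmonic of $w$, in the variables $(y,z/\ve)$, on at most $\Xi/\ve$ balls of radius comparable to $1/K$ rescaled to unit size. The large parameter is then at least $|l|\kappa/\Xi$, and the constants are powers of $L$. For $J$ large, $\ve\Lambda w$ is $\approx$ a wave supported in the cell, with profile
\[
|N|^{2\alpha}|\partial_\phi|^{2\alpha}\ww+O(\Xi\kappa^{-1}E).
\]

By \eqref{eik}, the terms of $\mathcal W$ in which $\partial_\sigma+(u_1+v)\cdot\nabla_\ve$ falls on the phase are $O(\Xi\ve\kappa E)$. The other terms that contain $\ve\partial_z$ or the radial mean velocity are $O(\Xi\ve E)$. The quadratic term is $O(\Xi\ve^{1/2}\kappa E)$. What remains is $\Ll_0(\ww,\varpi)+O(\Xi\kappa^{-1}E)$. By \eqref{env}, the errors due to the time cutoff are smaller than every power of $Q$. Thus
\begin{equation}\label{osc}
\mathcal W\approx(f+\mathcal R)\big|_{\phi=\kappa\Phi},\qquad\mathcal R=O(\Xi\ee^3E),
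\end{equation}
where $\mathcal R=\mathcal R(v,f)$ is a wave profile supported where $\chi_{\rm cell}$ is.

\medskip\noindent\emph{The mean part.}
By \eqref{Eaxi} and \eqref{mean}, the first two terms of \eqref{split} are
\begin{equation}\label{meanpart}
\approx v_t+\nu\Lambda v+\PP\big(\Ll_{u_1}v+\Bb(v,v)+\mathcal M\big),
\end{equation}
where
\[
\mathcal M=\dv_\ve\sum\langle w\otimes w\rangle-\dv_r\big(\chi_w^2(T_1+\Sigma[v])\big).
\]
For a symmetric axisymmetric tensor $\mathsf S$, the $\theta$ and $z$ components of $\dv_\ve\mathsf S$ are $\dv_r(\mathsf S_{r\theta},\mathsf S_{rz})+\ve\partial_z(\mathsf S_{z\theta},\mathsf S_{zz})$. A radial field $\mathsf fe_r$ equals $\ve\partial_z(\int_r^\infty\mathsf f\,dr)e_z$ modulo gradients.

By Lemma \ref{le:pulse}(ii), the stress of the leading terms $\ww^\pm$ minus $\chi_w^2(T_1+\Sigma[v])$ has integral zero over each period. Its time primitive $\mathcal G$, starting from $t=-1$, is therefore $O(\ve\Xi)$. Hence
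\[
\PP\mathcal M=\PP(\partial_t\dv_r\mathcal G+\mathcal M'),\qquad\mathcal M'=O(\Xi\ee^2).
\]
Each term of $\mathcal M'$ contains $\ww'$, or a factor $\kappa^{-1}$ or $\ve$. These fields are smooth at the axis and supported in $r,|z|\le\Xi$. So the pointwise bounds give $O_s$ bounds, at the cost of a factor $\Xi$. Integration by parts in time gives
\begin{equation}\label{SM}
\Ss\mathcal M=\PP\dv_r\mathcal G-\nu\Ss\Lambda\dv_r\mathcal G+\Ss\mathcal M'=O_s(\Xi\ee^2).
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:stage}]
Let $f$ now denote the collection of all the sources. Starting from $(0,0)$, iterate the map
\[
(v,f)\mapsto\Big(-\Ss\big(\Ll_{u_1}v+\Bb(v,v)+\mathcal M\big),\ -\mathcal R\Big).
\]
By Lemmas \ref{le:basic} and \ref{le:feedback}, \eqref{osc} and \eqref{SM}, it preserves the bounds $v=O_s(\ee)$, $f=O(\ee^2E)$.

Suppose that two such pairs differ by $O_s(m\ee)$ and $O(m\ee^2E)$. Every term of $\mathcal R$, $\mathcal G$ and $\mathcal M'$ is built from products of factors with Lipschitz estimates. The oscillation $e^{i\kappa\Phi}$ is not among these factors, because we compare wave profiles. So $\mathcal R$, $\mathcal G$ and $\mathcal M'$ change by
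\[
O(\Xi m\ee^4E),\qquad O(\Xi\ve m\ee),\qquad O(\Xi m\ee^2).
\]
With Lemma \ref{le:feedback}, the two images differ by $O_s(m\ee/\lambda)$ and $O(m\ee^2E/\lambda)$.

At the $k$-th iterate, the expressions in \eqref{osc} and \eqref{meanpart} are differences between the values of the nonlinear terms at two consecutive iterates. So they have size $\Xi\lambda^{-k}$. Passing to the $H^n$ norm costs at most $Q^{-C(n+1)}$. For large $k$ and small $Q$, \eqref{split} gives $\|\Ee(u)\|_{H^n}\le Q^n$.

The bounds on $\|u\|_{H^k}$ follow from the same estimates. The pulses have average zero and vanish at both ends of $I$. Finally, $v(-1)=0$ and $\ee\le\delta_*$.
\end{proof}

\subsection{Finishing the proof}

\noindent\emph{Joining the stages.}
At the end of a stage $u-u^*=O_s(\delta_*)$ is axisymmetric and divergence free. By \eqref{contract}, its norm in the variables of the next stage is at most $\lambda^{(\beta-a)/2}\delta_*$ for small $Q$. For small $\eta$ this is less than $\delta_*^{1+\eta}$, the next value of $\delta_*$.

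Let the next $v_0$ be the restriction of this field to the frequencies allowed in Proposition \ref{pr:stage}. In the old variables, the discarded frequencies have $|\xi|\ge\lambda^\beta K$ or $|\zeta|\ge\lambda^{1+D}$. By the definition of $O_s$, the discarded part is at most $Q^n$ in $H^n$, after decreasing $Q(n)$.

Take $Q_0$ small, choose $n_j\to\infty$ with $Q_j\le Q(n_j)$, and start with $v_0=0$. Return to the original variables and write $\tau=|t|$. Call a function \emph{flat} if each of its $H^k$ norms is $\lesssim\tau^n$ for every $n$. We have obtained a divergence free $u$ on $[-Q_0,0)$ with $\|u\|_{H^k}\lesssim\tau^{-C(k+1)}$. Its jumps at the times $-Q_j$ are flat. Between the jumps $u_t-\mathcal N(u)$ is flat, where
\[
\mathcal N(u)=-\nu(-\Delta)^\alpha u-\PP(u\cdot\nabla u).
\]

\medskip\noindent\emph{Smoothness in time.}
The norms $[u]_k=\sum_{l\le k}\tau^{C(l+1)}\|u\|_{H^l}$ are bounded. On bounded sets,
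\[
[\mathcal N(u)-\mathcal N(u')]_k\lesssim\tau^{-C'}[u-u']_{k+3},
\]
with $C'$ independent of $k$. Cover $[-Q_0,0)$ by intervals $I_i$ of length comparable to $\tau^{C'+1}$, with a partition of unity $\varphi_i$ at that scale.

Let $u_{i,N}$ be the $N$-th Picard iterate for $u_t=\mathcal N(u)$, started from the value of $u$ at a point of $I_i$. It is a polynomial in $t$ of degree less than $2^N$. Induction on $N$ gives $[u-u_{i,N}]_k\le C_{k,N}\tau^N$ on $I_i$. Choose $N_i\to\infty$ so slowly that $2^{N_i}\le1/\tau$ and that $u-u_{i,N_i}$ and $u-u_{i,N_i-1}$ are flat.

The differences of the $u_{i,N_i}$ on overlapping intervals are then flat polynomials. So are the residuals $\mathcal N(u_{i,N_i-1})-\mathcal N(u_{i,N_i})$. By Markov's inequality all their time derivatives are flat. Therefore $\tilde u=\sum\varphi_iu_{i,N_i}$ is smooth, $\tilde u-u$ is flat, and $\tilde u_t-\mathcal N(\tilde u)$ is flat together with all its time derivatives.

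Multiply $\tilde u$ by a smooth function of time that vanishes near $-Q_0$ and equals $1$ near $0$. Define $f=\tilde u_t-\mathcal N(\tilde u)$ for $t<0$, and $f=0$ for $t\ge0$. Then $f\in C_c^\infty((-Q_0,\infty);H^\infty)$, and $\tilde u$ solves \eqref{NS} from rest.

\medskip\noindent\emph{Blow-up.}
Let $\phi_\tau=\tau^{-4\beta}\chi(|x|/\tau^\beta)\,re_\theta$. This field is axisymmetric, so it sees only the average of $u$ over rotations. On its support $q\sim\tau$. By Lemma \ref{le:ref} and Proposition \ref{pr:stage}, the average equals $\bar u+o(\tau^{-a})$ there. Hence \eqref{size} gives
\[
\int\tilde u\cdot\phi_\tau\,dx\gtrsim\tau^{-a}.
\]
Since $\|\phi_\tau\|_{L^1}\sim1$ and $\|\phi_\tau\|_{\dot B^\sigma_{1,1}}\sim\tau^{-\beta\sigma}$ for $\sigma>0$, both lower bounds follow by duality. A translation of time by $T^*=Q_0$ completes the proof of Theorem \ref{Mthm}. \qed

\end{document}
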